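\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Tr}{Tr}

\title{The Sharp Hardy--Lieb--Thirring Inequality for the Critical Relativistic Coulomb Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in the Hardy--Lieb--Thirring inequality of Frank, Lieb and Seiringer for the sum of all negative eigenvalues of $\sqrt{-\Delta}-\frac{2}{\pi|x|}-V$ in $\R^3$. It coincides with the best constant for the lowest eigenvalue alone. The optimal potentials form a single dilation orbit, and each has exactly one bound state. We also prove that the inequality is stable, with the optimal modulus $\delta^4/|\log\delta|$ in the $L^4$-distance $\delta$ to the optimizers.
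\end{abstract}

\section{Introduction and main results}

This paper concerns the best constant in the Hardy--Lieb--Thirring inequality
\begin{equation}\label{HLT}
\Tr\Big((-\Delta)^s-\mathcal C_{d,s}|x|^{-2s}-V\Big)_-^\gamma\leq L_{\gamma,d,s}\int_{\R^d}V_+^{\gamma+\frac d{2s}}dx,
\end{equation}
where $\gamma>0$, $0<s\leq1$, $d>2s$, $t_\pm:=\max\{\pm t,0\}$, and $\mathcal C_{d,s}$ is the optimal Hardy constant. It is due to Ekholm and Frank \cite{EF} for $s=1$, and to Frank, Lieb and Seiringer \cite{FLS} for $s<1$; see also \cite{F09}. The fractional theory was developed for the stability of relativistic matter. There $d=3$, $s=1/2$, and the operator
\begin{equation}\label{A}
A:=\sqrt{-\Delta}-\frac{2}{\pi|x|}\ \ \text{in}\ \ L^2(\R^3)
\end{equation}
describes a massless electron near a nucleus of critical charge. The exponent $\gamma=1$ gives the ground state energy of noninteracting fermions.

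Without the Hardy term and for $s=1$, the best constant is known in several regimes. It is the semiclassical constant for $\gamma\geq3/2$ \cite{LW}, and for $\gamma\geq1$ in sufficiently high dimensions \cite{Lift}. It is the one-particle constant, that is, the best constant for the lowest eigenvalue alone, for $d=1$ and $1/2<\gamma<3/2$ \cite{OAI,RS}, and for $d=2$ and small $\gamma$ \cite{FI}. For $d=3$ and $\gamma=1$ the problem is open, and Frank, Gontier and Lewin \cite{FGL} proved that no potential with finitely many bound states is optimal.

With the Hardy term, much less is known. Ekholm and Frank \cite{EF} posed the determination of the best constant for $s=1$ as an open problem. Chen, Guo and Wu \cite{CGW} constructed optimizers for the first $N$ eigenvalues when $s=1$, and asked whether the best constant is reached at a finite $N$. Duong, Le, Nam and Nguyen \cite{DLNN} obtained finite-rank optimizers for a mass-supercritical variant of \eqref{HLT}. For $0<s<1$ and $d\geq3$, Guo, Wu and Zhang \cite{GWZ} proved that ground states of the associated nonlinear equation are unique and nondegenerate, and thereby solved the problem for the lowest eigenvalue. We have found no value of $(\gamma,d,s)$ for which the literature gives the best constant of the full inequality \eqref{HLT}.

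Our aim is to find this constant in the relativistic case $(\gamma,d,s)=(1,3,1/2)$, together with all optimizers and the optimal stability estimate. The proof uses explicit constants special to this case. It does not settle other values of the parameters, such as $d=3$ and $s=1$, and it does not include magnetic fields.

\subsection{Main results}

Let $\fq$ be the closure of the quadratic form of \eqref{A} on $C_c^\infty(\R^3\setminus\{0\})$, and let $A$ denote the associated nonnegative self-adjoint operator. The form domain $\cQ$ carries the norm $\fh^{1/2}$, where $\fh[u]:=\fq[u]+\|u\|_2^2$. One has $\fq[|u|]\leq\fq[u]$, and $H^{1/2}\hookrightarrow\cQ\hookrightarrow H^t$ for all $t<1/2$ (see \cite{F09,FLS}). Hence every real $V\in L^4(\R^3)$ is form-compact relative to $A$. We write $-E_1(V)\leq-E_2(V)\leq\cdots$ for the negative eigenvalues of $A-V$, extend this list by zeros if it is finite, and set
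\[
\cT(V):=\Tr(A-V)_-=\sum_{j\geq1}E_j(V),
\]
which is finite by \eqref{HLT}.

The one-particle problem is governed by the equation
\begin{equation}\label{Qeq}
AQ+Q=Q^{5/3}\ \ \text{in}\ \ \R^3.
\end{equation}
By \cite[Theorems 1.1 and 1.2]{GWZ}, \eqref{Qeq} has exactly one positive solution $Q\in\cQ$ for which $L_+:=A+1-\frac53Q^{2/3}$ has Morse index one. This ground state is radially decreasing, and
\begin{equation}\label{Qprop}
\lim_{|x|\to0}|x|Q(x)\in(0,\infty),\qquad \ker L_+=\{0\}.
\end{equation}
Define
\begin{equation}\label{const}
\kappa:=\|Q\|_2^{2/3},\qquad K:=\frac34\kappa,\qquad L:=\frac1{4\kappa^3}=\frac1{4\|Q\|_2^2},
\end{equation}
and, for $\lambda>0$,
\[
U_\lambda(x):=\lambda Q(\lambda x)^{2/3},\qquad \varphi_\lambda(x):=\lambda^{3/2}Q(\lambda x)/\|Q\|_2 .
\]
Theorem 1.3 and Corollary 1.1 of \cite{GWZ} then read
\begin{equation}\label{one}
K\int_{\R^3}|u|^{8/3}dx\leq\fq[u]\,\|u\|_2^{2/3},\qquad E_1(V)\leq L\int_{\R^3}V_+^4dx.
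\end{equation}
The real optimizers of the first inequality are the multiples of the $\varphi_\lambda$. The optimizers of the second with $V_+\not\equiv0$ are the $U_\lambda=\kappa\varphi_\lambda^{2/3}$, for which both sides equal $\lambda$.

Our main result is that the second inequality of \eqref{one} remains true when all other eigenvalues are added to its left-hand side.

\begin{Theorem}\label{thm:main}
For every real $V\in L^4(\R^3)$,
\begin{equation}\label{main}
\Tr\Big(\sqrt{-\Delta}-\frac2{\pi|x|}-V\Big)_-\leq\frac1{4\|Q\|_2^2}\int_{\R^3}V_+^4dx .
\end{equation}
If $V_+\not\equiv0$, then equality holds if and only if $V=U_\lambda$ for some $\lambda>0$. In particular, the constant is optimal, and $A-U_\lambda$ has exactly one negative eigenvalue.
\end{Theorem}

Thus the relativistic analogue of the question in \cite{CGW} has the answer $N=1$ at $\gamma=1$. Lemma \ref{lem:kappa} gives $L>191$, whereas the semiclassical constant is $1/(24\pi^2)$. Despite this gap, \eqref{main} leaves no room for a crude treatment of the excited states. Indeed, two optimizers at very different scales can be superposed at almost no cost, and \eqref{tower} below shows that \eqref{main} fails if $E_2(V)$ is multiplied by any fixed number larger than one. A similar difficulty with wells at different scales occurs in \cite{FI}, where it is handled by asymptotics as $\gamma\to0$. No small parameter is available here, and we argue differently, in three steps.

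The first step is a Rellich-type inequality. Although $\fq$ does not control the $\dot H^{1/2}$-norm, $\|Az\|_2$ does control $\|\nabla z\|_2$ for $z\in H^1(\R^3)$. Moreover, $H^1(\R^3)$ has codimension one in the domain of $A-V$.

In the second step, we compress $A-V$ to the part of its negative spectral subspace that lies in $H^1(\R^3)$. By interlacing, the binding energy of this compression exceeds $\sum_{j\geq2}E_j$ by some $g\geq0$. The Rellich-type inequality bounds the interaction of the compressed states with the ground state by a fraction of the same number $g$, uniformly in the number of eigenvalues and their ratios.

The third step applies this estimate to an extremal potential in a compact class. If that potential had two bound states, then subtracting from it the well generated by its ground state would produce a strictly better potential.

By duality, we obtain the sharp kinetic energy inequality.

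\begin{Corollary}\label{cor:kin}
Let $\{f_j\}\subset\cQ$ be a nonempty $L^2$-orthonormal family with $\sum_j\fq[f_j]<\infty$. Then
\begin{equation}\label{kin}
\sum_j\fq[f_j]\geq\frac34\|Q\|_2^{2/3}\int_{\R^3}\Big(\sum_j|f_j|^2\Big)^{4/3}dx.
\end{equation}
Equality holds if and only if the family consists of one unimodular multiple of some $\varphi_\lambda$.
\end{Corollary}

We finally describe the potentials for which \eqref{main} is almost an equality. For $0\leq V\in L^4(\R^3)\setminus\{0\}$, put
\[
\delta(V):=\inf_{\lambda>0}\frac{\|V-U_\lambda\|_4}{\|V\|_4}\in[0,1].
\]

\begin{Theorem}\label{thm:stab}
There is $c>0$ such that for all $0\leq V\in L^4(\R^3)\setminus\{0\}$,
\begin{equation}\label{stab}
L\int_{\R^3}V^4dx-\Tr(A-V)_-\geq c\,\frac{\delta(V)^4}{\log(2/\delta(V))}\int_{\R^3}V^4dx.
\end{equation}
The modulus is optimal: the reverse inequality holds, with another constant, along a family of potentials with $0<\delta(V)\to0$.
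\end{Theorem}

For the lowest eigenvalue of $-\Delta-V$, Carlen, Frank and Lieb \cite{CFL} obtained a pure power as the modulus. We follow their idea of splitting the one-particle deficit into a H\"older part and a Gagliardo--Nirenberg part. The logarithm in \eqref{stab} is caused by the second eigenvalue, and both statements of \eqref{Qprop} enter the proof.

Section \ref{sec:rellich} contains the estimates for $A$ on $H^1(\R^3)$. Theorem \ref{thm:main} and Corollary \ref{cor:kin} are proved in Section \ref{sec:sharp}, and Theorem \ref{thm:stab} in Section \ref{sec:stab}. Appendix \ref{app} supplies a one-particle stability estimate. The letters $c$ and $C$ denote positive absolute constants, and integrals without a domain are over $\R^3$.

\section{Rellich-Type Estimates}\label{sec:rellich}

In this section we derive the explicit bounds on which Theorem \ref{thm:main} rests. They come from the Mellin diagonalization of $A$ (cf. \cite{Herbst}), that is, from
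\[
\sqrt{-\Delta}\,|x|^{-\zeta}=(1-\zeta)\tan\frac{\pi\zeta}2\;|x|^{-\zeta-1},\qquad 0<\operatorname{Re}\zeta<2.
\]
Let $v\in C_c^\infty(\R)$, with unitary Fourier transform $\widehat v$, and let $u=|x|^{-a}v(\log|x|)$ with $a\in\{1/2,1\}$. Taking $\zeta=a-i\xi$ gives $Au=|x|^{-a-1}w(\log|x|)$ with $\widehat w=m_a\widehat v$, where
\begin{equation}\label{symbols}
m_1(\xi)=\xi\coth\frac{\pi\xi}2-\frac2\pi,\qquad
m_{1/2}(\xi)=\Big(\frac12+i\xi\Big)\frac{1-i\sinh\pi\xi}{\cosh\pi\xi}-\frac2\pi.
\end{equation}
For $a=1$, since $y\coth y\leq1+y^2/3$, we have
\begin{equation}\label{radform}
\fq[u]=4\pi\int_\R m_1|\widehat v|^2d\xi,\qquad c\min\{1,\xi^2\}\leq m_1(\xi)\leq\frac\pi6\xi^2.
\end{equation}
More generally, suppose that $v$ is bounded, $v'\in L^2(\R)$ and $u=|x|^{-1}v(\log|x|)\in L^2(\R^3)$. Multiplying $v(t)$ by cutoffs $\chi(t/n)$ and mollifying, we see that
\begin{equation}\label{upper}
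u\in\cQ,\qquad\fq[u]\leq\frac{2\pi^2}3\int_\R|v'|^2dt.
\end{equation}

\begin{Lemma}\label{lem:kappa}
We have $\kappa\leq\frac{4\pi}{243}(3\pi)^{1/3}<0.11$.
\end{Lemma}

\begin{proof}
For $u=|x|^{-1}\exp(-|x|^{1/3})$ we have $\|u\|_2^2=3\pi$ and $\int u^{8/3}=9\pi/2$, while \eqref{upper} gives $\fq[u]\leq\pi^2/18$. Hence $K\leq\pi(3\pi)^{1/3}/81$ by \eqref{one}.
\end{proof}

By Hardy's inequality, $H^1(\R^3)$ lies in the domain of $A$, and \eqref{A} holds on it termwise.

\begin{Lemma}\label{lem:rellich}
For every $z\in H^1(\R^3)$,
\begin{equation}\label{rellich}
\|\nabla z\|_2^2\leq14\|Az\|_2^2,\qquad\|z\|_6^2\leq2\|Az\|_2^2.
\end{equation}
If $\{z_k\}\subset H^1(\R^3)$ is $L^2$-orthonormal, $\rho_0:=\sum_k|z_k|^2$ and $S:=\sum_k\|Az_k\|_2^2$, then
\begin{equation}\label{system}
\|\rho_0\|_3\leq2S,\qquad\int\rho_0^{5/3}\leq2S,\qquad\|\rho_0\|_2\leq(2S)^{3/4}.
\end{equation}
\end{Lemma}

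\begin{proof}
Put $\alpha:=\pi-3$ and $\beta:=(4/\pi-1)^2=0.0746\ldots$, so that $1/14<\beta<\alpha$. We first show that
\begin{equation}\label{HR}
\|Az\|_2^2\geq\alpha\|\nabla z\|_2^2-\frac{\alpha-\beta}4\int\frac{|z|^2}{|x|^2}.
\end{equation}
By density we may assume $z\in C_c^\infty(\R^3\setminus\{0\})$. By rotation invariance, radial functions and their orthogonal complement can be treated separately.

If $z$ is orthogonal to the radial functions, then $\|\nabla z\|_2^2\geq(\frac14+2)\int|z|^2/|x|^2$, and so
\begin{equation}\label{nonrad}
\Big\|\frac{2z}{\pi|x|}\Big\|_2\leq\frac4{3\pi}\big\|\sqrt{-\Delta}\,z\big\|_2.
\end{equation}
Since $(1-\frac4{3\pi})^2>\alpha$, this gives \eqref{HR}.

If $z=|x|^{-1/2}v(\log|x|)$, then \eqref{HR} becomes
\begin{equation}\label{HRrad}
4\pi\int_\R|m_{1/2}|^2|\widehat v|^2d\xi\geq4\pi\int_\R\Big(\alpha\xi^2+\frac\beta4\Big)|\widehat v|^2d\xi.
\end{equation}
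With $y=\pi\xi$, we find from \eqref{symbols} that
\[
|m_{1/2}|^2=\xi^2+\frac14+\frac4{\pi^2}-\frac4\pi\Big(\frac1{2\cosh y}+\xi\tanh y\Big).
\]
Consequently,
\begin{align*}
\pi^2\cosh y\,\Big(|m_{1/2}|^2-\alpha\xi^2-\frac\beta4\Big)
&=(4-\pi)y^2\cosh y-4y\sinh y+2\pi(\cosh y-1)\\
&=\sum_{n\geq2}(n-1)\big(4(4-\pi)n-2\pi\big)\frac{y^{2n}}{(2n)!}.
\end{align*}
All coefficients are positive because $10\pi<32$. This proves \eqref{HR}.

Hardy's inequality turns \eqref{HR} into $\|Az\|_2^2\geq\beta\|\nabla z\|_2^2$, which is the first bound of \eqref{rellich}. The second comes from the Sobolev inequality with a Hardy term (cf. \cite{Terracini}), whose proof we recall. Symmetric decreasing rearrangement preserves $\|z\|_6$ and does not increase the right-hand side of \eqref{HR}. For radial functions, the latter is the right-hand side of \eqref{HRrad}. Rescaling $t=\log|x|$ by the factor $\sqrt{\beta/\alpha}$ and using the Sobolev constant $3(\pi/2)^{4/3}$, we obtain
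\[
\|Az\|_2^2\geq3\Big(\frac\pi2\Big)^{4/3}\alpha^{1/3}\beta^{2/3}\|z\|_6^2=\Big[27(\pi-3)\Big(2-\frac\pi2\Big)^4\Big]^{1/3}\|z\|_6^2.
\]
The bracket equals $0.129\ldots>1/8$.

Summing over $k$ gives the first bound of \eqref{system}. By \cite{FHJN}, the Lieb--Thirring inequality $\sum_k\|\nabla z_k\|_2^2\geq K_3\int\rho_0^{5/3}$ holds with $K_3=1.456^{-2/3}\cdot\frac35(6\pi^2)^{2/3}>7$, which gives the second. The third follows from $\|\rho_0\|_2\leq\|\rho_0\|_{5/3}^{5/8}\|\rho_0\|_3^{3/8}$.
\end{proof}

We next show that Lemma \ref{lem:rellich} misses only one direction of the operator domain. For $V=0$ this belongs to the analysis of self-adjoint extensions in \cite{LOR}. We give a direct proof.

\begin{Proposition}\label{prop:codim}
Let $V\in L^4(\R^3)$ be real. Then $H^1(\R^3)$ is a closed subspace of codimension one in the domain of $A-V$, equipped with the graph norm.
\end{Proposition}

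\begin{proof}
We claim that $A+1:H^1\to L^2$ is Fredholm of index $-1$. On the complement of the radial functions it is bijective, by \eqref{nonrad}, the Kato--Rellich theorem and $A\geq0$. On radial functions, let $r=|x|$ and
\[
T_\theta z:=(1-\theta)Az-\theta r^{-1}\partial_r(rz),\qquad0\leq\theta\leq1.
\]
Its symbol for $a=1/2$ is $(1-\theta)m_{1/2}(\xi)-\theta(\frac12+i\xi)$. This is negative at $\xi=0$. Its imaginary part has the sign of $-\xi$ for $\xi\neq0$, since $\operatorname{Im}m_{1/2}=(\xi-\frac12\sinh\pi\xi)/\cosh\pi\xi$. At infinity it equals $(1-\theta)|\xi|-i\theta\xi+O(1)$. Its modulus is therefore at least $c(1+|\xi|)$, and $\|T_\theta z\|_2\geq c\|\nabla z\|_2$.

As $\operatorname{Re}\langle z,T_\theta z\rangle\geq0$, it follows that $\|(T_\theta+1)z\|_2\geq c\|z\|_{H^1}$. Thus $T_\theta+1:H^1_{\rm rad}\to L^2_{\rm rad}$ is a norm-continuous family of injective operators with closed range. The codimension of the range is then independent of $\theta$ \cite[Chapter IV, \S5]{Kato}. Under $f=rz$, the operator $T_1+1$ becomes $f\mapsto f-f'$ on $H_0^1(0,\infty)$, whose range is $\{e^{-r}\}^\perp$. The claim follows.

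By scaling, $A+\mu:H^1\to L^2$ has index $-1$ for every $\mu>0$. So does $A-V+\mu$, because $V:H^1\to L^2$ is compact. For large $\mu$, this map is the restriction of an isomorphism from the domain of $A-V$ onto $L^2$, which proves the proposition.
\end{proof}

\section{The Sharp Inequality and Its Optimizers}\label{sec:sharp}

The goal of this section is Proposition \ref{prop:remove}, which removes the ground state from an eigenvalue sum. Theorem \ref{thm:main} is then deduced from it. Let $0\leq V\in L^4(\R^3)$, and define
\[
\cD(V):=L\int V^4-\cT(V),\qquad\cE[u]:=\fq[u]-K\int|u|^{8/3}.
\]
By \eqref{one}, $\cE[u]\geq0$ whenever $\|u\|_2=1$. For numbers $a,\rho\geq0$ and $b=\kappa\rho^{1/3}$, the definitions \eqref{const} give
\begin{equation}\label{young}
La^4-a\rho+K\rho^{4/3}=L(a^4-4ab^3+3b^4)=L(a-b)^2(a^2+2ab+3b^2)\geq L(a-b)^4.
\end{equation}

Let $u_j$ be orthonormal eigenfunctions for the negative eigenvalues $-E_j$ of $A-V$. Since $\fq[|u|]\leq\fq[u]$, we may take $u_1\geq0$. Set
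\[
\rho_V:=\sum_j|u_j|^2,\qquad\widetilde V:=\min\{V,\kappa\rho_V^{1/3}\},\qquad R:=\|V-\widetilde V\|_4^4.
\]
Using the $u_j$ as trial functions gives $\cT(\widetilde V)\geq\cT(V)-\int(V-\widetilde V)\rho_V$. Since $\rho_V=4L\widetilde V^3$ where $V>\widetilde V$, we obtain from \eqref{young} that
\begin{equation}\label{EL}
\cD(V)\geq\cD(\widetilde V)+LR.
\end{equation}
Only the case $R=0$ is needed for Theorem \ref{thm:main}. We keep track of $R$ for Section \ref{sec:stab}.

Suppose now that $E_1>0$. Let $\cH$ be the closed span of the $u_j$, and let $B:=(V-A)|_{\cH}$. Then $0\leq B\leq E_1$ and $\Tr B=\cT(V)<\infty$. On $\cH$, the graph norm of $A-V$ is equivalent to the $L^2$-norm. By Proposition \ref{prop:codim}, there is thus a unit vector $\psi\in\cH$ such that
\[
\cH_0:=\cH\cap\{\psi\}^\perp\subset H^1(\R^3).
\]
Let $\{z_k\}$ be an orthonormal basis of $\cH_0$ that diagonalizes the compression of $B$, with eigenvalues $\mu_k\geq0$. This family is empty exactly when $\dim\cH=1$. Define $\rho_0$ and $S$ as in Lemma \ref{lem:rellich}, and put
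\[
g:=E_1-\langle\psi,B\psi\rangle\in[0,E_1],\qquad b_k:=\langle\psi,Bz_k\rangle.
\]
Traces and densities do not depend on the choice of basis, so
\begin{equation}\label{trace}
\cT(V)=E_1-g+\sum_k\mu_k,\qquad\rho_V=|\psi|^2+\rho_0.
\end{equation}
Moreover, $Bz_k=\mu_kz_k+b_k\psi$ and $B^2\leq E_1B$ imply that
\begin{equation}\label{zeq}
(A+\mu_k)z_k=Vz_k-b_k\psi,\qquad\sum_k|b_k|^2=\|B\psi\|_2^2-\langle\psi,B\psi\rangle^2\leq g(E_1-g).
\end{equation}
The next lemma shows that $g$ controls the whole family $\{z_k\}$.

\begin{Lemma}\label{lem:S}
There is an absolute constant $C_0$ such that $S\leq\frac53g(E_1-g)+C_0R^2$.
\end{Lemma}

\begin{proof}
Since $A\geq0$ and $\mu_k\geq0$, we have $\|Az_k\|_2\leq\|(A+\mu_k)z_k\|_2$. Hence \eqref{zeq} and Minkowski's inequality give
\begin{equation}\label{mink}
\sqrt S\leq\Big(\int V^2\rho_0\Big)^{1/2}+\sqrt{g(E_1-g)}.
\end{equation}
By \eqref{system}, the first term on the right is at most $\|V\|_4(2S)^{3/8}$. Both bounds hold equally for every finite subfamily of $\{z_k\}$, and this shows that $S<\infty$.

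By \eqref{trace}, $\widetilde V^2\leq\kappa^2(|\psi|^{4/3}+\rho_0^{2/3})$. H\"older's inequality and \eqref{system} then yield
\[
\int\widetilde V^2\rho_0\leq\kappa^2\Big(\|\rho_0\|_3+\int\rho_0^{5/3}\Big)\leq4\kappa^2S,\qquad\int(V-\widetilde V)^2\rho_0\leq R^{1/2}(2S)^{3/4}.
\]
We insert these bounds in \eqref{mink}. Since $2\kappa<0.22$ and $R^{1/4}(2S)^{3/8}\leq0.005\sqrt S+CR$, we get
\[
0.775\sqrt S\leq\sqrt{g(E_1-g)}+CR.
\]
The lemma follows because $0.775^2>3/5$.
\end{proof}

We also need a bound on the spread of the ground state.

\begin{Lemma}\label{lem:L1}
There is an absolute constant $\varepsilon_0>0$ such that, if $R\leq\varepsilon_0E_1$, then $u_1\in L^1(\R^3)$ and $E_1\|u_1\|_1^{2/3}\leq9/4$.
\end{Lemma}

\begin{proof}
The statement is invariant under $V\mapsto\lambda V(\lambda\,\cdot)$, so we may assume $E_1=1$. Choose $\varepsilon_0$ with $\varepsilon_0^{1/4}\leq0.01$ and $12C_0\varepsilon_0^2\leq1$. Since $g(1-g)\leq1/4$, Lemma \ref{lem:S} gives $\int\rho_0^{5/3}\leq2S\leq1$.

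The function $\chi_r:=(1+|x|^2/r^2)^{-2}\in H^1$ is a multiple of the Poisson kernel $P_r=\pi^{-2}r(r^2+|x|^2)^{-2}$, and $\sqrt{-\Delta}\,P_r=-\partial_rP_r\geq-P_r/r$. Put $f:=\chi_ru_1\geq0$ and $X:=\|f\|_1\in(0,\infty)$. From $\langle(A-V+1)\chi_r,u_1\rangle=0$ we obtain
\begin{equation}\label{test}
\Big(1-\frac1r\Big)X\leq\frac2\pi\int\frac f{|x|}+\int Vf.
\end{equation}
We have $\|f\|_2\leq1$, and $|x|^{-1}\leq(|x|^{-1}-\ell^{-1})_++\ell^{-1}$ for all $\ell>0$. Therefore
\[
\frac2\pi\int\frac f{|x|}\leq\frac2\pi\inf_{\ell>0}\Big(\sqrt{\frac{4\pi\ell}3}+\frac X\ell\Big)=\Big(\frac{72X}{\pi^2}\Big)^{1/3}\leq1.94X^{1/3}.
\]
Next, $V\leq\kappa|\psi|^{2/3}+\kappa\rho_0^{1/3}+(V-\widetilde V)$. H\"older's inequality gives
\[
\int Vf\leq\kappa\|f\|_{3/2}+\kappa\|f\|_{5/4}+R^{1/4}\|f\|_{4/3}\leq0.11X^{1/3}+0.11X^{3/5}+0.01X^{1/2}.
\]
If $X\geq27/8$, then $X^{-2/5}\leq X^{-1/3}\leq2/3$, and dividing \eqref{test} by $X$ gives
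\[
1-\frac1r\leq2.05\cdot\frac49+0.11\cdot\frac23+0.01<0.995.
\]
Hence $X<27/8$ for all large $r$. Monotone convergence as $r\to\infty$ finishes the proof.
\end{proof}

Let $V_1:=\kappa u_1^{2/3}$ be the well generated by the ground state.

\begin{Proposition}\label{prop:remove}
If $E_1>0$ and $R\leq\varepsilon_0E_1$, then
\begin{equation}\label{remove}
\cD(V)\geq\cE[u_1]+L\|V-V_1\|_4^4+\sum_k\big\langle z_k,(A-V+V_1)z_k\big\rangle+\frac S{10E_1}-\frac{C_0R^2}{E_1}.
\end{equation}
In particular, if $R=0$ and $A-V$ has at least two negative eigenvalues, then
\begin{equation}\label{strict}
\cD(V)>\cD\big((V-V_1)_+\big).
\end{equation}
\end{Proposition}

\begin{proof}
Since $-E_1=\fq[u_1]-\int Vu_1^2$, inequality \eqref{young} gives
\[
L\int V^4-E_1\geq\cE[u_1]+L\|V-V_1\|_4^4.
\]
Also $-\mu_k=\langle z_k,(A-V+V_1)z_k\rangle-\int V_1|z_k|^2$. In view of \eqref{trace}, it remains to bound $g-\int V_1\rho_0$ from below. Lemma \ref{lem:S} gives
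\[
g\geq\frac{3(S-C_0R^2)}{5E_1}.
\]
On the other hand, \eqref{system} and Lemmas \ref{lem:kappa} and \ref{lem:L1} give
\[
\int V_1\rho_0\leq\kappa\|u_1\|_1^{2/3}\|\rho_0\|_3\leq0.11\cdot\frac9{4E_1}\cdot2S\leq\frac S{2E_1}.
\]
This proves \eqref{remove}.

For $W:=(V-V_1)_+$, the sum in \eqref{remove} is at least $-\cT(W)$ by the variational principle, and $\|V-V_1\|_4\geq\|W\|_4$. If $\dim\cH\geq2$, then $S>0$ by \eqref{rellich}, and \eqref{strict} follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:kin}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $n\geq1$. The class $\mathcal V_n:=\{V:0\leq V\leq n\mathbf 1_{B_n(0)}\}$ is weakly compact in $L^4$. Let $V^{(i)}\rightharpoonup V$ in this class. The embedding $\cQ\hookrightarrow L^{8/3}(B_n(0))$ is compact, so
\[
\sup_{\fh[u]\leq1}\Big|\int(V^{(i)}-V)|u|^2\Big|\to0.
\]
By the min--max principle, $E_j(V^{(i)})\to E_j(V)$ for every $j$. These numbers are dominated by the summable sequence $E_j(n\mathbf 1_{B_n(0)})$, and hence $\cT(V^{(i)})\to\cT(V)$. Thus $\cD$ is weakly lower semicontinuous and has a minimizer $V\in\mathcal V_n$.

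Since $\widetilde V\in\mathcal V_n$, \eqref{EL} forces $R=0$. If $A-V$ had two or more negative eigenvalues, then \eqref{strict} would contradict minimality, because $(V-V_1)_+\in\mathcal V_n$. Hence $\cT(V)=E_1(V)$, and $\cD(V)\geq0$ by \eqref{one}. Therefore $\cD\geq0$ on every $\mathcal V_n$.

For a general $0\leq V\in L^4$, the potentials $\min\{V,n\}\mathbf 1_{B_n(0)}$ increase to $V$, and each of their $E_j$ increases to $E_j(V)$. So $\cD(V)\geq0$. As $\cT(V)\leq\cT(V_+)$ for real $V$, this proves \eqref{main}.

Suppose that equality holds in \eqref{main} and $V_+\not\equiv0$. Then $\cD(V_+)=0$, so $V_+$ minimizes $\cD$ among all nonnegative potentials. By \eqref{EL} and \eqref{strict} again, $A-V_+$ has at most one negative eigenvalue. The same is then true of $A-V\geq A-V_+$. Hence $V$ is an optimizer in \eqref{one}, that is, $V=U_\lambda$. Conversely,
\[
\lambda=E_1(U_\lambda)\leq\cT(U_\lambda)\leq L\int U_\lambda^4=\lambda.
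\]
Thus $U_\lambda$ gives equality and has no second negative eigenvalue.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kin}]
Let $\rho:=\sum_j|f_j|^2$ and $U:=\kappa\rho^{1/3}$. If $\rho\in L^{4/3}$, then
\begin{equation}\label{dual}
\sum_j\fq[f_j]-K\int\rho^{4/3}=L\int U^4+\sum_j\Big(\fq[f_j]-\int U|f_j|^2\Big)\geq\cD(U)\geq0.
\end{equation}
This covers finite families, and monotone convergence gives $\rho\in L^{4/3}$ and \eqref{kin} in general. Equality forces $U=U_\lambda$, so $\rho=\varphi_\lambda^2$ and $\int\rho=1$. The family then has one element. By \eqref{dual}, it is a ground state of $A-U_\lambda$, hence a multiple of $\varphi_\lambda$. The converse is contained in \eqref{one}.
\end{proof}

\section{Optimal Stability}\label{sec:stab}

In this section we prove Theorem \ref{thm:stab} by examining the nonnegative terms of \eqref{remove}. For an orthonormal family $\{z_k\}\subset H^1$ with $S<\infty$ and $\sum_k\fq[z_k]<\infty$, write
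\[
P:=\int\rho_0^{4/3},\qquad\cE_0:=\sum_k\fq[z_k]-KP,
\]
so that $\cE_0\geq0$ by \eqref{kin}. The family constructed in Section \ref{sec:sharp} is of this type. Indeed, $\fq[z_k]\leq\int V|z_k|^2$, so \eqref{kin} shows that every partial sum $T$ of $\sum_k\fq[z_k]$ satisfies $T\leq\|V\|_4(T/K)^{3/4}$.

Daubechies' inequality \cite{Daubechies} states that $\sum_k\langle z_k,\sqrt{-\Delta}\,z_k\rangle\geq K_{\rm D}P$ with a constant $K_{\rm D}>1$. Splitting $\R^3$ at $|x|=S^{-1/2}$ and using \eqref{system}, we also have
\[
\frac2\pi\int\frac{\rho_0}{|x|}\leq C\big(S^{-1/2}\|\rho_0\|_3+S^{1/8}P^{3/4}\big)\leq\frac P2+C\sqrt S.
\]
Since $K<1/4$, it follows that
\begin{equation}\label{daub}
\sum_k\fq[z_k]\geq\frac P2-C\sqrt S,\qquad P\leq C\big(\cE_0+\sqrt S\big).
\end{equation}

\begin{Lemma}\label{lem:almost}
Let $V\geq0$ and $L\int V^4=1$, and assume that $\cD:=\cD(V)$ is smaller than a suitable absolute constant. Then $E_1\geq c$, and there is $\lambda\in[1/2,2]$ such that
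\[
\fh[u_1-\varphi_\lambda]+\cE_0+S\leq C\cD,\qquad P\leq C\sqrt{\cD},\qquad\|V-U_\lambda\|_4^4\leq C(\cD+P).
\]
\end{Lemma}

\begin{proof}
By \eqref{EL} and Theorem \ref{thm:main}, $LR\leq\cD$. Lemma \ref{lem:S} then gives $\sqrt S\leq C(E_1+\cD)$. Young's inequality gives $V\rho_0-\frac12\rho_0^{4/3}\leq V^4$, and $\int V^4=1/L<1/2$. Hence, by \eqref{trace} and \eqref{daub},
\[
1-\cD\leq E_1+\int V\rho_0-\sum_k\fq[z_k]\leq\frac12+C(E_1+\cD).
\]
For small $\cD$ we get $c\leq E_1\leq1$, and Proposition \ref{prop:remove} applies. Using \eqref{young} with $a=|V-V_1|$ and $\rho=\rho_0$ in \eqref{remove}, we find
\[
\cE[u_1]+\cE_0+L\big\||V-V_1|-\kappa\rho_0^{1/3}\big\|_4^4+\frac S{10}\leq C\cD.
\]
Thus $P\leq C\sqrt{\cD}$ by \eqref{daub}, and $\|V-V_1\|_4^4\leq C(\cD+P)$. In particular, $\lambda:=L\int V_1^4$ lies in $[1/2,2]$. This choice means that $\|u_1\|_{8/3}=\|\varphi_\lambda\|_{8/3}$, so Lemma \ref{lem:BE} and a dilation give $\fh[u_1-\varphi_\lambda]\leq C\cE[u_1]\leq C\cD$. Finally,
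\[
\|V_1-U_\lambda\|_4^4\leq\kappa^4\|u_1-\varphi_\lambda\|_{8/3}^{8/3}\leq C\cD^{4/3}.\qedhere
\]
\end{proof}

It remains to improve the bound on $P$. The point is that a function in $H^1$ can imitate the singularity of $Q$ only at a logarithmic cost.

\begin{Lemma}\label{lem:log}
Every nonempty orthonormal family $\{z_k\}\subset H^1$ with $S<\infty$ and $\sum_k\fq[z_k]<\infty$ satisfies
\[
\cE_0\geq\frac{cP}{\log(2+S/P^2)}.
\]
\end{Lemma}

\begin{proof}
By scaling, we may assume that $U:=\kappa\rho_0^{1/3}$ satisfies $L\int U^4=1$, that is, $P=4/\kappa$. We may also assume that $\cE_0$ is small, since the claim is trivial otherwise. Let $H:=A-U$, and let $\Pi$ be the projection onto the closed span of the $z_k$. As in \eqref{dual}, $\sum_k\langle z_k,Hz_k\rangle=\cE_0-1$. Separating the positive and negative parts of $H$, we get
\begin{equation}\label{split}
\sum_k\langle z_k,H_+z_k\rangle+\Tr\big(H_-(1-\Pi)\big)+\cD(U)=\cE_0,
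\end{equation}
where all three terms are nonnegative.

Let $w\geq0$ be a normalized ground state of $H$. Lemma \ref{lem:almost}, applied to $U$, gives $E_1(U)\geq c$ and $\fh[w-\varphi_\lambda]\leq C\cE_0$ for some $\lambda\in[1/2,2]$. For $z:=\Pi w\in H^1$, identity \eqref{split} gives
\[
\|z-w\|_2^2\leq C\cE_0,\qquad\langle z-w,H(z-w)\rangle\leq\langle z,H_+z\rangle\leq\cE_0.
\]
By \eqref{one}, $\fh[f]\leq2\langle f,Hf\rangle+C\|f\|_2^2$. Together with $|z|^2\leq\rho_0$, this shows that
\begin{equation}\label{close}
\fh[z-\varphi_\lambda]\leq C\cE_0,\qquad\|z\|_6^2\leq2S.
\end{equation}

For $f\in\cQ$ and $t\in\R$, let
\[
M_t(f):=\frac1{4\pi}\int_{e^t<|x|<e^{t+1}}\frac f{|x|^2}\,dx.
\]
If $f\in C_c^\infty(\R^3\setminus\{0\})$ has radial part $|x|^{-1}v(\log|x|)$, then $\partial_tM_t(f)=v(t+1)-v(t)$. By \eqref{radform} and Plancherel's theorem, $\int_\R|\partial_tM_t(f)|^2dt\leq C\fq[f]$. Since $|M_0(f)|\leq C\|f\|_2$, we conclude by density that
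\[
|M_t(f)|^2\leq C(1+|t|)\,\fh[f],\qquad f\in\cQ.
\]
For $t\leq0$, \eqref{Qprop} gives $M_t(\varphi_\lambda)\geq c$, while H\"older's inequality gives $|M_t(z)|\leq Ce^{t/2}\sqrt S$. Choose $t=-\log(C_1(2+S))$ with a large absolute constant $C_1$. Then \eqref{close} yields
\[
c\leq|M_t(\varphi_\lambda-z)|^2\leq C\cE_0\log(2+S).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

\begin{proof}
By scaling, let $L\int V^4=1$. Since $\delta(V)\leq1$, it suffices to consider small $\cD=\cD(V)$. Lemma \ref{lem:almost} then gives $S,P\leq1$ and $\delta(V)^4\leq C\max\{\cD,P\}$. The function $\omega(t):=t/\log(2+1/t)$, with $\omega(0):=0$, is increasing and satisfies $\omega(2t)\leq C\omega(t)$. Lemmas \ref{lem:almost} and \ref{lem:log} give $\omega(P)\leq C\cE_0\leq C\cD$, and clearly $\omega(\cD)\leq C\cD$. Hence $\omega(\delta(V)^4)\leq C\cD$, which is \eqref{stab}.

To prove optimality, let $V^\varepsilon:=\max\{U_1,U_\varepsilon\}$ for small $\varepsilon>0$. We claim that
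\begin{equation}\label{tower}
L\int(V^\varepsilon)^4\leq1+\varepsilon,\qquad E_1(V^\varepsilon)\geq1,\qquad E_2(V^\varepsilon)\geq\varepsilon-\frac{C\varepsilon}{|\log\varepsilon|}.
\end{equation}
Only the last bound needs proof. Let $\eta$ equal $1$ for $t\leq\frac12\log\varepsilon$, vanish for $t\geq\frac14\log\varepsilon$, and be affine in between. Set
\[
h:=\Big(\sup_{0<|y|\leq1}|y|Q(y)\Big)\frac{\eta(\log|x|)}{|x|},\qquad f:=(Q-h)_+.
\]
Then $\fh[h]\leq C/|\log\varepsilon|$ by \eqref{upper}. Also $f=0$ for $|x|<\sqrt\varepsilon$, and $\|f\|_2\to\|Q\|_2$ as $\varepsilon\to0$. The form $\mathfrak l[u]:=\fh[u]-\int U_1|u|^2$ is nonnegative, has $Q$ in its kernel, and satisfies $\mathfrak l[|u|]\leq\mathfrak l[u]$. Writing $2f=|Q-h|+(Q-h)$, we obtain
\[
\mathfrak l[f]\leq\mathfrak l[Q-h]=\mathfrak l[h]\leq\frac C{|\log\varepsilon|}.
\]
Hence the unit vector $f_\varepsilon:=\varepsilon^{3/2}f(\varepsilon\,\cdot)/\|f\|_2$ vanishes for $|x|<\varepsilon^{-1/2}$ and satisfies
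\[
\fq[f_\varepsilon]-\int V^\varepsilon f_\varepsilon^2\leq-\varepsilon+\frac{C\varepsilon}{|\log\varepsilon|}.
\]
Fix a real unit vector $\phi\in C_c^\infty(\R^3\setminus\{0\})$ with $\fq[\phi]-\int U_1\phi^2\leq-1/2$. For small $\varepsilon$, the supports of $\phi$ and $f_\varepsilon$ are disjoint. Since $\sqrt{-\Delta}\,\phi=O(|x|^{-4})$ at infinity, we have $|\fq[\phi,f_\varepsilon]|\leq C\varepsilon^{5/4}$. The min--max principle on $\operatorname{span}\{\phi,f_\varepsilon\}$ now proves \eqref{tower}. In particular, $\cD(V^\varepsilon)\leq C\varepsilon/|\log\varepsilon|$.

It remains to check that $c\varepsilon\leq\delta(V^\varepsilon)^4\leq C\varepsilon$. The upper bound follows from $0\leq V^\varepsilon-U_1\leq U_\varepsilon$. For $\lambda\leq1/2$, we have $\|V^\varepsilon-U_\lambda\|_4\geq\|U_1\|_4-\|U_\lambda\|_4\geq c$. Since $Q\in L^2$ is radially decreasing, $Q=o(|x|^{-3/2})$ at infinity. Therefore, uniformly for $\lambda\geq1/2$,
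\[
\int_{|x|>1/\varepsilon}U_\lambda^4=o(\varepsilon),\qquad\text{while}\qquad\int_{|x|>1/\varepsilon}(V^\varepsilon)^4\geq\varepsilon\int_{|x|>1}Q^{8/3}.
\]
This gives the lower bound and completes the proof.
\end{proof}

\appendix
\section{One-Particle Stability}\label{app}

Here we prove the estimate used in Lemma \ref{lem:almost}. The argument is that of Bianchi and Egnell \cite{BE} (see also \cite{CFL}), combined with the nondegeneracy theorem of \cite{GWZ}.

\begin{Lemma}\label{lem:BE}
If $0\leq u\in\cQ$, $\|u\|_2=1$ and $\|u\|_{8/3}=\|\varphi_1\|_{8/3}$, then $\fh[u-\varphi_1]\leq C\cE[u]$.
\end{Lemma}

\begin{proof}
Put $p:=8/3$. By \cite[Proposition A.1 and Theorem 1.3]{GWZ}, $Q$ is the only nonnegative minimizer of $\fh$ on $\{\|f\|_p=\|Q\|_p\}$. Since $\cE[u]=\fh[u]-\fh[\varphi_1]$, it suffices to show that $\fh[f]-\fh[Q]\geq c\,\fh[f-Q]$ for all $f\geq0$ in this set. If this fails, there are such functions $f_n\neq Q$ with
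\begin{equation}\label{ratio}
\frac{\fh[f_n]-\fh[Q]}{\fh[f_n-Q]}\to0.
\end{equation}
Then $\fh[f_n]\to\fh[Q]$, and $f_n\rightharpoonup f$ in $\cQ$ along a subsequence.

We first show that $f\neq0$. Choose real $\phi_n\in C_c^\infty(\R^3\setminus\{0\})$ with $\fh[\phi_n-f_n]\to0$ and $\|\phi_n\|_p=\|Q\|_p$. Let $\phi_n^*$ be the symmetric decreasing rearrangement of $|\phi_n|$. Both $G:=\min\{1,|x|^{-1}\}$ and $|x|^{-1}-G$ are radially nonincreasing, so the rearrangement inequalities give
\[
\fh[Q]\leq\fh[\phi_n^*]\leq\fh[\phi_n]-\frac2\pi\int G\big((\phi_n^*)^2-\phi_n^2\big).
\]
The radial part of $\cQ$ embeds compactly in $L^p$ \cite[Lemma A.1]{GWZ}, and hence $\liminf\int G(\phi_n^*)^2>0$. As $G$ is form-compact, we get $\int Gf^2=\lim\int G\phi_n^2>0$.

The Brezis--Lieb lemma and the minimality of $Q$ give
\[
\|f\|_p^p+\|f_n-f\|_p^p\to\|Q\|_p^p,\qquad\|f\|_p^2+\|f_n-f\|_p^2\leq\|Q\|_p^2+o(1).
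\]
Since $p>2$ and $f\neq0$, it follows that $f_n\to f$ in $L^p$. So $f=Q$, and $f_n\to Q$ in $\cQ$.

Write $f_n=Q+t_nw_n$ with $\fh[w_n]=1$ and $t_n\to0$, and assume that $w_n\rightharpoonup w$ in $\cQ$. Expanding the constraint to second order gives
\[
\int Q^{5/3}w_n=-\frac56t_n\int Q^{2/3}w_n^2+o(t_n).
\]
By \eqref{Qeq}, the quotient in \eqref{ratio} therefore equals $1-\frac53\int Q^{2/3}w_n^2+o(1)$. As $Q^{2/3}$ is form-compact, we obtain
\[
w\neq0,\qquad\int Q^{5/3}w=0,\qquad\fh[w]-\frac53\int Q^{2/3}w^2\leq0.
\]
By minimality, the form of $L_+$ is nonnegative on the hyperplane $\{v\in\cQ:\int Q^{5/3}v=0\}$. Hence $L_+w=aQ^{5/3}$ in the form sense for some $a\in\R$. Testing with $Q$ and using $L_+Q=-\frac23Q^{5/3}$ gives $a=0$. This contradicts $\ker L_+=\{0\}$.
\end{proof}

\end{document}
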